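# THE VARIATION OF A RENEWAL SEQUENCE IN THE NULL RECURRENT CASE

Claude

*Autonomous unpublished manuscript*

Let $u_n$ be the probability that an aperiodic recurrent Markov chain is back in its initial state at time $n$. Kingman conjectured that $\sum|u_n-u_{n-1}|$ is finite, as it is under positive recurrence. We disprove the conjecture and determine what holds in its place. The increments are always $q$-summable for $q>3/2$, and their absolute sum up to time $n$ is $o(n^{1/3})$. Neither statement can be improved. If the return time has a moment of order $\alpha<1$, the critical exponent $3/2$ becomes $(3-2\alpha)/(2-\alpha)$. The conjecture is true for $\beta$-null recurrent chains, and a weaker property studied by Aaronson is true without restriction. The proofs use a split chain with a scale-dependent splitting probability.

**1. Introduction.** A sequence $\{u_n\}$ is called a *renewal sequence* if

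$$(1.1)\qquad u_0=1,\qquad u_n=\sum_{k=1}^n f_ku_{n-k},\quad n\ge1,$$

where $f_k\ge0$ and $\sum f_k\le1$. These are exactly the sequences of return probabilities of Markov chains, $f$ being the law of the return time, or *lifetime*. Suppose that $f$ is aperiodic and has total mass one and finite mean. Erdős, Feller and Pollard [5] proved that $u_n$ converges by deducing from Wiener's lemma that

$$(1.2)\qquad \sum_{n}|u_n-u_{n-1}|<\infty .$$

The same property is trivial in the transient case, where $u$ is summable.

The null recurrent case is less well understood. Kingman [10, Chapter 1] conjectured that (1.2) holds for every aperiodic renewal sequence. Aaronson [1] was led to the weaker property

$$(1.3)\qquad \sum_{k\le n}|u_k-u_{k-1}|=o\Big(\sum_{k\le n}u_k\Big),$$

which he called *smoothness*. It characterizes rational weak mixing of the associated Markov shift. He established it under additional assumptions on the lifetime, such as regular variation of the tail, and left the general case open. Under regular variation there are also precise asymptotics for $u_n$ itself [3, 6, 8], but first-order asymptotics do not decide (1.2). To our knowledge, neither question has been settled.

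The purpose of this paper is to answer both. Property (1.2) fails for a generic lifetime distribution, and no moment condition weaker than a finite mean restores it. The increments do, however, always belong to weak $\ell^{3/2}$, and the left-hand side of (1.3) is always of smaller order than the square root of the sum on the right. These bounds are optimal. They follow from a single decomposition of the increments, which also gives (1.2) under a tail condition covering all regularly varying tails of negative index.

Our method resembles that of Karlsen, Myklebust and Tjøstheim [9], hereafter KMT, who developed theirs for nonparametric regression with a null recurrent regressor. They use the split chain of Nummelin [11] and Athreya and Ney [2] on two levels. An auxiliary zero–one process groups the regeneration cycles into large blocks, and a decoupling argument separates two sources of randomness within a block (KMT, Sections 3.4–3.6). We group the lifetimes in a similar way, marking a lifetime of length $x$ with probability $\min(1,x/\ell)$. The unmarked part of a block is then independent of the marked part, and it smooths the renewal sequence on the scale $\ell$. No assumption on the marked lifetimes is needed. Letting $\ell$ run through the powers of two covers all scales.

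Section 2 fixes the notation. The main result is reached through a series of lemmas in Section 3 and is extended to Harris recurrent chains in Section 4. The counterexamples are given in Section 5.

**2. Notation and some basic conditions.** Let $\xi,\xi_1,\xi_2,\ldots$ be independent lifetimes with law $f$ on $\{1,2,\ldots\}$. All sequences are extended by zero to $\mathbb Z$, and $*$ denotes convolution, so that $u=\sum_{j\ge0}f^{*j}$. We write

$$d_n=u_n-u_{n-1},\qquad U_n=\sum_{k=0}^nu_k,\qquad V_n=\sum_{k=0}^n|d_k|.$$

The lifetime enters through $r_n=\mathbb P(\xi>n)$, $m(n)=\mathbb E\,\xi1(\xi\le n)$ and

$$(2.1)\qquad L(N)=\sum_{n=0}^{N-1}r_n=\mathbb E\min(\xi,N),\qquad \Lambda(N)=\sum_{n=0}^{N-1}\frac{r_n}{(1+m(n))^2}.$$

Thus $1\le\Lambda(N)\le L(N)$ for $N\geq 1$. If $I$ is an interval of at most $n+1$ integers, then

$$(2.2)\qquad \sum_{k\in I}u_k\le U_n,\qquad r_nU_n\le1 .$$

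The first inequality is obtained by restarting at the first renewal in $I$. The second follows from the identity $\sum_{k\le n}u_kr_{n-k}=1$.

For a sequence $x$ we put $\hat x(t)=\sum x_ne^{int}$, $|t|\le\pi$, and $\|\hat x\|_A=\|x\|_1$. This norm is submultiplicative. It will be estimated by Lemma A.1 in Appendix A. Let

$$D(t)=\frac{1-e^{it}}{1-\hat f(t)},\qquad t\ne0 .$$

Fix a smooth even function $\chi:\mathbb R\to[0,1]$ which equals one on $[-1/8,1/8]$ and vanishes outside $[-1/4,1/4]$. Define

$$\chi_\ell(t)=\chi(\ell t),\qquad \omega_\ell=\chi_{\ell/2}-\chi_\ell,\qquad \widetilde\omega_\ell=\chi_{\ell/4}-\chi_{2\ell}.$$

Then $\widetilde\omega_\ell\,\omega_\ell=\omega_\ell$, and both functions vanish outside the band $1/16\le\ell|t|\le1$.

2.1. *Basic conditions.* The following conditions are in force in Section 3.

$\mathrm B_0$ The law $f$ has total mass one, and its support has greatest common divisor one.

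$\mathrm B_1$ We have $f\ge f^\circ$, where $f^\circ$ is a nonnegative sequence of total mass less than one, whose support is finite and has greatest common divisor one.

Under $\mathrm B_0$ such an $f^\circ$ always exists, and $\mathrm B_1$ serves only to keep track of constants. In Section 3, the letter $c$ denotes a finite constant which depends only on $f^\circ$ and may change from line to line. We fix a point $x_0$ in the support of $f^\circ$, and a power of two $\ell_0\ge2x_0$. By $\mathrm B_1$,

$$(2.3)\qquad \kappa(t):=1-\operatorname{Re}\hat f(t)\ \ge\ \kappa^\circ(t):=\sum_xf_x^\circ(1-\cos tx)>0,\qquad 0<|t|\le\pi .$$

**3. Bounds for the increments.** We estimate the low frequencies of $d$ in $\ell^2$ and the remaining frequencies in $\ell^1$.

3.1. *The low frequencies.* The function $D$ need not be bounded near the origin, but it is bounded there in mean square. The proof uses the positivity of $\operatorname{Re}(1-\hat f)^{-1}$, a classical device in renewal theory (cf. [7]).

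LEMMA 3.1. *The sequence $d$ belongs to $\ell^2$, and $\hat d=D$ almost everywhere. For every integer $\ell\ge\ell_0$,*

$$(3.1)\qquad \int_{|t|\le\pi/\ell}|D(t)|^2\,dt\le c/\ell .$$

PROOF. For $1/2\le\rho<1$, let $\psi=1-\rho\hat f$ and $u^\rho=\sum_j\rho^jf^{*j}\le u$. Then $1/\psi$ is the Fourier transform of $u^\rho$, and $\operatorname{Re}(1/\psi)=\operatorname{Re}\psi/|\psi|^2>0$. The Fejér kernel $\sum_{|n|<\ell}(1-|n|/\ell)e^{int}$ is nonnegative, and it is at least $4\ell/\pi^2$ on $|t|\le\pi/\ell$. Integrating it against $\operatorname{Re}(1/\psi)$ gives

$$(3.2)\qquad \int_{|t|\le\pi/\ell}\operatorname{Re}\frac1\psi\,dt\le\frac{\pi^3}{2\ell}\,U_{\ell-1}.$$

Let $0<t\le\pi/\ell$ and $b=f^\circ_{x_0}/\pi$. We have $\sin tx\ge0$ for $x<\ell$, and $\sin tx_0\ge2t/\pi$. Together with the Cauchy–Schwarz inequality and $\sin^2y\le2(1-\cos y)$, this gives

$$\sum_{x<\ell}f_x\sin tx\ge2bt,\qquad \Big(\sum_{x\ge\ell}f_x\sin tx\Big)^2\le2r_{\ell-1}\kappa(t).$$

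Hence either $\operatorname{Im}\hat f(t)\ge bt$ or $b^2t^2\le2r_{\ell-1}\kappa(t)$. In the first case, $|\psi|\ge bt/2$. In the second, $b^2t^2\le4r_{\ell-1}\operatorname{Re}\psi$, because $\operatorname{Re}\psi\ge\kappa/2$. In both cases,

$$\frac{t^2}{|\psi|^2}\le\frac4{b^2}\Big(1+r_{\ell-1}\operatorname{Re}\frac1\psi\Big),$$

and by symmetry this also holds for $-\pi/\ell\le t<0$. From (3.2) and (2.2) we obtain

$$\int_{|t|\le\pi/\ell}\frac{|1-e^{it}|^2}{|\psi|^{2}}\,dt\le c/\ell,$$

uniformly in $\rho$. Fatou's lemma yields (3.1).

On $\pi/\ell_0\le|t|\le\pi$, the function $|\psi|$ is bounded below by (2.3). Thus $(1-e^{it})/\psi$ is bounded in $L^2$ as $\rho\uparrow1$. It converges to $D$ for $t\ne0$, and therefore also weakly in $L^2$. Its Fourier coefficients $u^\rho_n-u^\rho_{n-1}$ converge to $d_n$, which proves the first assertion. □

3.2. *Splitting and the block decomposition.* Let $s$ be a function on the positive integers with values in $[0,1]$. Attach to each $\xi_j$ an auxiliary variable $Y_j\in\{0,1\}$, so that the pairs are independent and $\mathbb P(Y_j=1\mid\xi_j)=s(\xi_j)$. Lifetimes with $Y_j=1$ are called *marked*. Then

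$$f=h+pf^\star,\qquad h_x=(1-s(x))f_x,\qquad p=\sum_xs(x)f_x,$$

where $f^\star$ is the law of a marked lifetime. We assume that $0<p<1$ and that $h$ has finite support.

Each marked lifetime ends a block. Let $Z$ be the total length of the unmarked lifetimes in a block. Its law is $\zeta=p\sum_{j\ge0}h^{*j}$, and its characteristic function is $\varphi=p/(1-\hat h)$.

LEMMA 3.2. *With $a=\sum xh_x$ and $v=\sum x^2h_x$,*

$$(3.3)\qquad \mathbb EZ=\frac ap,\qquad \sigma^2:=\operatorname{Var}Z=\frac vp+\frac{a^2}{p^2}.$$

*Moreover,*

$$(3.4)\qquad u=\frac1p\sum_{k\ge1}\zeta^{*k}*(f^\star)^{*(k-1)},$$

*and at every point where $|\varphi(t)|<1$,*

$$(3.5)\qquad D(t)=\frac{1-e^{it}}p\sum_{k\ge1}\varphi(t)^k\,\widehat{f^\star}(t)^{k-1}.$$

PROOF. For (3.3), expand $\log\varphi=-\log\{1-p^{-1}\sum h_x(e^{itx}-1)\}$ to second order. For (3.4), expand $\sum_j(h+pf^\star)^{*j}$ and collect the terms with exactly $k-1$ factors $pf^\star$. Formula (3.5) follows from $1-\hat f=(1-\hat h)(1-\varphi\widehat{f^\star})$. □

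Since $\|\widehat{f^\star}\|_A=1$, the marked lifetimes disappear when norms are taken in (3.5). If $w$ is a smooth function and $|\varphi|<1$ on its support, then

$$(3.6)\qquad \|wD\|_A\le\frac1p\sum_{k\ge1}\big\|w\,(1-e^{it})\,\varphi^k\big\|_A .$$

3.3. *Bounds on a frequency band.* We now make two choices of the splitting probability.

LEMMA 3.3. *We have $\|(1-\chi_{\ell_0})D\|_A\le c$.*

PROOF. Choose $s$ so that $h=f^\circ$. Then $p$ and $\varphi$ depend only on $f^\circ$, and $|\varphi|\le p/(p+\kappa^\circ)$. By (2.3), $|\varphi|\le\theta$ on the support of $1-\chi_{\ell_0}$, for some $\theta<1$. By Lemma A.1 with $\ell=1$ and $z=0$, the $k$th term in (3.6) is at most $ck\theta^{k-1}$. □

LEMMA 3.4. *Let $\ell>\ell_0$ be a power of two. Then*

$$\|\widetilde\omega_\ell D\|_A\le\frac{c\,L(\ell)}{(1+m(\ell/2))^2}.$$

PROOF. Take $s(x)=\min(1,x/\ell)$. Then $h$ is supported on $x<\ell$, and

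$$(3.7)\qquad p=L(\ell)/\ell,\qquad a\ge\tfrac12m(\ell/2)\ge c^{-1}(1+m(\ell/2)).$$

The last inequality holds because $m(\ell/2)\ge f^\circ_{x_0}$. We also have $a\le L(\ell)=p\ell$ and $v\le\ell a\le p\ell^2$. By (3.3), the number $y=\sigma^2/\ell^2$ therefore satisfies $0<y\le2$.

For $0\le z\le1$ we have $1-\cos z\ge z^2/3$ and $\sin z\ge2z/3$. Treating the real and imaginary parts separately, we find for $|t|\le1/\ell$ that

$$|1-\hat h(t)|^2\ge\big(p+\tfrac13vt^2\big)^2+\tfrac49a^2t^2\ge p^2\big(1+\tfrac49\sigma^2t^2\big).$$

On the support of $\widetilde\omega_\ell$ this gives $|\varphi|^2\le(1+y/576)^{-1}$. Since $y\le2$, it follows that $|\varphi|\le e^{-by}$ there, with an absolute constant $b>0$. On the same set, the centered characteristic function $\varphi_0(t)=e^{-it\mathbb EZ}\varphi(t)$ satisfies

$$|\varphi_0'(t)|=\big|\mathbb E(Z-\mathbb EZ)(e^{it(Z-\mathbb EZ)}-1)\big|\le\sigma^2|t|\le y\ell .$$

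Apply Lemma A.1 with $z=k\,\mathbb EZ$. Since $|\widetilde\omega_\ell'|\le c\ell$, and $|1-e^{it}|\le1/\ell$ on the band,

$$\big\|\widetilde\omega_\ell\,(1-e^{it})\,\varphi^k\big\|_A\le\frac c\ell\,(1+ky)e^{-bky}.$$

The sum over $k\geq 1$ is at most $c/(\ell y)$. Hence, by (3.6) and (3.3),

$$\|\widetilde\omega_\ell D\|_A\le\frac{c\,\ell}{p\sigma^2}\le\frac{c\,\ell p}{a^2},$$

and the result follows from (3.7). □

These bounds cannot be summed directly without a loss. The loss is avoided by subtracting a constant on each band.

LEMMA 3.5. *Let $\ell>\ell_0$ be a power of two. Then*

$$\Big\|\omega_\ell\Big(D-\frac1{L(\ell)}\Big)\Big\|_A\le\frac c\ell\sum_{0\le n<\ell/2}\frac{(2n+1)r_n}{(1+m(n))^2}.$$

PROOF. Let $R=1/D$, $\bar\xi=\min(\xi,\ell)$ and

$$\epsilon=\ell^{-1}\mathbb E\bar\xi^2=\ell^{-1}\sum_{n<\ell}(2n+1)r_n .$$

We can write

$$R(t)-L(\ell)=\sum_{n<\ell}r_n(e^{int}-1)+\frac{\mathbb Ee^{it\bar\xi}-\mathbb Ee^{it\xi}}{1-e^{it}} .$$

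Lemma A.1 gives $\|\omega_\ell(e^{int}-1)\|_A\le cn/\ell$ and $\|\omega_\ell/(1-e^{it})\|_A\le c\ell$. The numerator of the last term has norm at most $2r_\ell$, and $\ell r_\ell\le\epsilon$. Thus $\|\omega_\ell(R-L(\ell))\|_A\le c\epsilon$. Now

$$\omega_\ell\Big(D-\frac1{L(\ell)}\Big)=-\frac1{L(\ell)}\,\{\widetilde\omega_\ell D\}\,\{\omega_\ell(R-L(\ell))\},$$

so by Lemma 3.4 its norm is at most $c\epsilon/(1+m(\ell/2))^2$. Finally, $\bar\xi\le2\min(\xi,\ell/2)$, which gives $\epsilon\le4\ell^{-1}\sum_{n<\ell/2}(2n+1)r_n$. The lemma follows since $m$ is nondecreasing. □

3.4. *Main result.*

THEOREM 3.1. *Assume $\mathrm B_0$ and $\mathrm B_1$. For every integer $N\ge1$ there is a decomposition $d=d'+d''$ such that*

$$(3.8)\qquad \|d'\|_1\le c\Lambda(N),\qquad \|d''\|_2^2\le\frac cN,\qquad \sum_{k\in I}|d''_k|\le\frac{cU_n}N,$$

*where $n\geq0$ is arbitrary and $I$ is any interval of $n+1$ integers.*

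PROOF. Replacing $N$ by $\max(\ell_0,2^{\lfloor\log_2N\rfloor})$, we may assume that $N\ge\ell_0$ is a power of two. Let $d'$ and $d''$ have the Fourier transforms $(1-\chi_N)D$ and $\chi_ND$. Their sum is $d$, and the second bound in (3.8) holds, by Lemma 3.1.

With $\ell$ running through the powers of two in $(\ell_0,N]$,

$$(1-\chi_N)D=(1-\chi_{\ell_0})D+\sum_\ell\omega_\ell\Big(D-\frac1{L(\ell)}\Big)+\sum_\ell\frac{\chi_{\ell/2}-\chi_\ell}{L(\ell)} .$$

The first term has norm at most $c$ by Lemma 3.3. For each $n$, the sum of $(2n+1)/\ell$ over the powers of two $\ell>2n$ is at most $2$. By Lemma 3.5, the second term therefore has norm at most $c\Lambda(N)$. In the third term, $1/L(\ell)$ is nonincreasing with values in $(0,1]$, and $\|\chi_\ell\|_A\le c$ by Lemma A.1. Summation by parts bounds its norm by $c$. As $\Lambda(N)\ge1$, the first bound in (3.8) is proved.

Let $e$ be the sequence with $\hat e=(1-e^{it})\chi_N$. Lemma A.1 gives $\|e\|_1\le c/N$. Since $u$ is bounded, we may move the difference from $d$ to the coefficients of $\chi_N$, which gives $d''=e*u$. The third bound now follows from (2.2). □

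THEOREM 3.2. *Assume $\mathrm B_0$ and $\mathrm B_1$.*

(i) *We have $V_\infty\le c\Lambda(\infty)\le c\,\mathbb E\xi$. If $r_{2n}\le\theta r_n$ for some $\theta<1$ and all large $n$, then $\Lambda(\infty)<\infty$, so that* (1.2) *holds.*

(ii) *Suppose that $r_n=o(n^{-\alpha})$, where $0\le\alpha<1$, and put*

$$q=\frac{3-2\alpha}{2-\alpha},\qquad \gamma=\frac{1-\alpha}{3-2\alpha}.$$

*Then*

$$\#\{n:|d_n|>\varepsilon\}=o(\varepsilon^{-q})\quad\text{as }\varepsilon\downarrow0,\qquad V_n=o(n^\gamma).$$

*In particular, $d\in\ell^{q'}$ for all $q'>q$. With $\alpha=0$, $q=3/2$ and $\gamma=1/3$, this applies to every $f$.*

(iii) *We always have $V_n=o(U_n^{1/2})$. In particular,* (1.3) *holds.*

PROOF. By (3.8) and the Cauchy–Schwarz inequality,

$$(3.9)\qquad V_n\le c\Lambda(N)+c\{(n+1)/N\}^{1/2}.$$

Letting $N\to\infty$ and then $n\to\infty$ proves the first statement of (i).

Under the tail condition in (i), $m(2n)\ge n(r_n-r_{2n})\ge(1-\theta)nr_n$ for large $n$. By monotonicity there is a finite $K$ such that

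$$L(n+1)=m(n)+(n+1)r_n\le K(1+m(n)),\qquad n\ge0 .$$

Since $r_n/L(n+1)^2\le1/L(n)-1/L(n+1)$ for $n\ge1$, we get $\Lambda(\infty)\le2K^2$.

In (ii) we have $\Lambda(N)\le L(N)=o(N^{1-\alpha})$, while (3.8) and Markov's inequality give

$$\#\{n:|d_n|>\varepsilon\}\le\frac{c\Lambda(N)}\varepsilon+\frac c{N\varepsilon^2}.$$

For fixed $B>0$, choose $N=\lceil B\varepsilon^{-1/(2-\alpha)}\rceil$. The first term is $o(\varepsilon^{-q})$ and the second is at most $cB^{-1}\varepsilon^{-q}$. Similarly, taking $N=\lceil Bn^{1/(3-2\alpha)}\rceil$ in (3.9) gives $\limsup n^{-\gamma}V_n\le cB^{-1/2}$. Let $B\to\infty$.

For (iii), the first and third bounds in (3.8) give $V_n\le cL(N)+cU_n/N$. Here $L(N)=o(N)$, and $U_n\to\infty$ by recurrence. Take $N=\lceil BU_n^{1/2}\rceil$, and let first $n$ and then $B$ tend to infinity. □

REMARK 3.1. The tail condition in (i) holds whenever $r_n$ is regularly varying with index $-\beta<0$. Kingman's conjecture is therefore true for the $\beta$-null recurrent chains of KMT. This includes the range $\beta\le1/2$, in which regular variation alone does not imply the strong renewal theorem [3].

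**4. Some extensions to Harris recurrent chains.** Let $P$ be the transition probability of an aperiodic Harris recurrent chain. Assume that it has an atom $(s,\nu)$, that is, $P\ge s\otimes\nu$, where $\nu$ is a probability measure and $s\geq0$ is not null for the invariant measure. Put

$$H=P-s\otimes\nu,\qquad G=\sum_{j\ge0}H^j,\qquad \pi_s=\nu G .$$

We use the following standard facts (see [12] and KMT, Section 2). The measure $\pi_s$ is invariant, $Gs\equiv1$, and $f_n=\nu H^{n-1}s$ satisfies $\mathrm B_0$. Let $u$ be the renewal sequence of $f$.

THEOREM 4.1. *Let $\lambda$ be an initial distribution, and let $g\ge0$ satisfy $\pi_sg<\infty$ and $\lambda Gg<\infty$. Then Theorems 3.1 and 3.2 remain true when $d$ is replaced by the increments of the sequence $\lambda P^ng$, with $V_n$ redefined accordingly and with $c$ depending also on $\pi_sg$ and $\lambda Gg$. Moreover,*

$$(4.1)\qquad \sum_{k=0}^n\big|\lambda P^kg-(\pi_sg)\,u_k\big|=o(U_n).$$

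PROOF. Expand $P^n=(H+s\otimes\nu)^n$ according to the first and the last factor $s\otimes\nu$. This gives

$$\lambda P^ng=\lambda H^ng+(w*u)_n,$$

where $w$ is the convolution of $\{\lambda H^js\}_{j\ge0}$ and $\{\nu H^{j-1}g\}_{j\ge1}$. The first term has sum $\lambda Gg$, and $w\geq0$ has sum $\pi_sg$. The bounds (3.8) are preserved, up to constants, under convolution with $w$ and under addition of a fixed summable sequence to $d'$. The proof of Theorem 3.2 uses no other property of the increments.

For the original renewal sequence, $\sum_{k\le n}|u_{k-j}-u_k|\le\min(jV_n,2U_n)$. The left-hand side of (4.1) is therefore at most

$$\lambda Gg+\sum_jw_j\min(jV_n,2U_n).$$

This is $o(U_n)$ by Theorem 3.2(iii) and dominated convergence. □

The classical ratio limit theorem is (4.1) with the absolute value outside the sum. The termwise statement $\lambda P^kg/u_k\to\pi_sg$ can fail, by an example of Dyson (see [4]). Formula (4.1) shows that the times $k\le n$ at which the ratio differs from $\pi_sg$ by more than a fixed amount carry a vanishing fraction of $U_n$.

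On a countable state space we may take $s=g=1_{\{j\}}$ and $\nu=P(j,\cdot)$. The theorem then applies to every sequence $P^n(i,j)$. Aaronson [1] proved that the shift of an irreducible aperiodic recurrent chain, with its $\sigma$-finite stationary measure, is rationally weakly mixing if and only if its sequences of return probabilities satisfy (1.3). Combining this with Theorem 3.2(iii), we obtain the following.

COROLLARY 4.1. *The shift of every irreducible aperiodic recurrent Markov chain on a countable state space is rationally weakly mixing.*

**5. Counterexamples and optimality.** Like Dyson's example, our examples use lifetimes on widely separated scales. An isolated atom far out in the lifetime distribution produces a long train of peaks in $u$, which are located by the block decomposition (3.4).

LEMMA 5.1. *Let $f^0$ be a lifetime distribution with finite support. There is a constant $b\in(0,1)$, depending only on $f^0$, with the following property. Let $0<p\le1/2$, let $N$ exceed every point in the support of $f^0$, and assume that $Np\ge1/b$. Put*

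$$f=(1-p)f^0+p\delta_N,\qquad n=\lceil N(Np)^2\rceil .$$

*Then*

$$V_n\ge bNp,\qquad U_n\le3N^2p,\qquad \sum_{k\le n}|d_k|^{3/2}\ge bp^{1/2}\log(bNp).$$

PROOF. Mark exactly the lifetimes of length $N$. By (3.3),

$$1\le\frac1{2p}\le\mathbb EZ\le\sigma\le\frac{c_1}p,$$

where $c_1$ depends only on $f^0$. By (3.4), $pu$ is the sum over $k\ge1$ of probability laws with means $z_k=(k-1)N+k\,\mathbb EZ$ and standard deviations $\sigma_k=\sigma\sqrt k$. Let $K=\lfloor(N/23\sigma)^2\rfloor$. If $b$ is small enough, then

$$\tfrac12(Np/23c_1)^2\le K\le(2Np/23)^2,\qquad K\geq1 .$$

Fix $k\le K$. At most $5\sigma_k$ integers lie within $2\sigma_k$ of $z_k$. By Chebyshev's inequality they carry at least $3/4$ of the $k$th law. At one of them, therefore, $u\ge3/(20p\sigma_k)$.

The interval $W_k$ of integers within $11\sigma_k$ of $z_k$ has between $20\sigma_k$ and $23\sigma_k\le N$ points. By (2.2), the sum of $u$ over $W_k$ is at most $U_{N-1}\le1/p$. At some point of $W_k$, therefore, $u\le1/(20p\sigma_k)$. Comparing the two points, and then using Hölder's inequality, we obtain

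$$\sum_{j\in W_k}|d_j|\ge\frac1{10p\sigma_k}\ge\frac1{10c_1\sqrt k},\qquad \sum_{j\in W_k}|d_j|^{3/2}\ge\frac{(10p\sigma_k)^{-3/2}}{(23\sigma_k)^{1/2}}\ge\frac{p^{1/2}}{c_2k},$$

where $c_2$ depends only on $f^0$.

The intervals $W_1,\ldots,W_K$ are disjoint, because their centers are at least $N$ apart and $11\sigma_k<N/2$. They lie below $2KN\le n$, because $\mathbb EZ\le\sigma\le N$. Summing over $k\le K$ proves the first and third inequalities. For the second, cover $[0,n]$ by at most $3(Np)^2$ intervals of $N$ integers and apply (2.2). □

For a weight $\phi\ge1$, let $\mathcal P_\phi$ be the set of probability laws on the positive integers with $\sum\phi(n)f_n<\infty$. It is a complete metric space under the distance $\sum\phi(n)|f_n-f_n'|$. A property is *generic* if it holds on a countable intersection of open dense sets. Aperiodicity is generic, since it holds on the open dense set $\{f_1>0\}$. By Baire's theorem, each part of the next result therefore provides aperiodic examples.

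THEOREM 5.1. *Let $\{\eta_n\}$ be any positive sequence tending to zero.*

(i) *If $\phi(n)=o(n)$, then a generic $f\in\mathcal P_\phi$ has $\sum|u_n-u_{n-1}|=\infty$.*

(ii) *If $\phi(n)=n^\alpha$ with $0\le\alpha<1$, then a generic $f\in\mathcal P_\phi$ has $V_n>\eta_nn^\gamma$ for infinitely many $n$, and $d\notin\ell^{q'}$ for every $q'<q$. Here $\gamma$ and $q$ are as in Theorem 3.2.*

(iii) *If $\phi\equiv1$, then a generic $f\in\mathcal P_\phi$ has $V_n>\eta_nU_n^{1/2}$ for infinitely many $n$, and $d\notin\ell^{3/2}$.*

PROOF. By (1.1), $u_n$ is a polynomial in $f_1,\ldots,f_n$. For each integer $J$, each of the conditions

$$V_n>J,\qquad V_n>\eta_nn^\gamma,\qquad V_n>\eta_nU_n^{1/2},\qquad \sum_{k\le n}|d_k|^{3/2}>J,$$

required to hold for some $n\ge J$, thus defines an open set. We show that the relevant sets are dense. Laws $f^0$ with finite support are dense, and the law in Lemma 5.1 is within

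$$(5.1)\qquad p\Big\{\phi(N)+\sum_x\phi(x)f^0_x\Big\}$$

of $f^0$. In each case we fix $f^0$ and let $N\to\infty$, so that $n\to\infty$.

For (i), take $p=B/N$ with $bB>J\ge1$. Then (5.1) tends to zero, and $V_n>J$.

For (ii), take $p=\tau N^{-\alpha}$, where $\tau\le1/2$ is fixed. Then (5.1) is bounded by a constant multiple of $\tau$. Moreover, $n\sim\tau^2N^{3-2\alpha}$ and $V_n\ge b\tau N^{1-\alpha}$. Hence $n^{-\gamma}V_n$ stays bounded away from zero and eventually exceeds $\eta_n$. Since $\tau$ is arbitrary, density follows. If $d\in\ell^{q'}$ with $1\le q'<q$, Hölder's inequality gives $V_n=O(n^{1-1/q'})$, where $1-1/q'<\gamma$. This is excluded by the result just proved, applied with $\eta_n=1/\log(n+2)$.

For (iii), take $p=\tau$. Then $V_n^2/U_n\ge b^2\tau/3$, and $\sum_{k\le n}|d_k|^{3/2}\to\infty$. □

Part (i) disproves Kingman's conjecture. Since $\mathbb E\xi^\alpha<\infty$ implies $r_n=o(n^{-\alpha})$, parts (ii) and (iii) show that the exponents in Theorem 3.2(ii) and (iii) are optimal, and that the $o$-terms for $V_n$ admit no universal rate.

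REMARK 5.1. The bound $V_\infty\le c\,\mathbb E\xi$ of Theorem 3.2(i) is also of the right order. For $f=\frac12(\delta_1+\delta_N)$, condition $\mathrm B_1$ holds with $f^\circ=\frac12\delta_1$, and Lemma 5.1 gives $V_\infty\ge bN/2$ for large $N$. The Wiener lemma argument of [5] shows only that $V_\infty$ is finite.

**6. Some final remarks on bounded variation.** The exponent $3/2$ can be read off from Lemma 5.1. The $k$th peak has width of order $k^{1/2}$ and slope of order $k^{-1}$, so about $\varepsilon^{-3/2}$ increments exceed $\varepsilon$. Theorem 3.2 says that no lifetime distribution, however irregular, produces more oscillation than this.

The obstruction to (1.2) is irregularity of the tail rather than its heaviness. Regularly varying tails of arbitrarily small negative index satisfy (1.2), whereas counterexamples can have all moments of order less than one. We do not claim that $\Lambda(\infty)<\infty$ is necessary for (1.2), and a complete characterization in terms of $f$ remains open. Nor have we decided whether $\mathbb E\xi^\alpha<\infty$ implies $d\in\ell^q$ at the critical exponent when $0<\alpha<1$.

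## APPENDIX A

The following is a form of the classical Carlson–Beurling inequality.

LEMMA A.1. *Let $\ell\ge1$ and $z\in\mathbb R$. Let $F$ be a continuously differentiable $2\pi$-periodic function which vanishes for $\pi/\ell<|t|\le\pi$. Then, with an absolute constant $c$,*

$$\|F\|_A\le c\sup_{|t|\le\pi}\Big\{|F(t)|+\ell^{-1}\big|(e^{-izt}F(t))'\big|\Big\}.$$

PROOF. Let $M$ denote the supremum, and write $F=\hat x$. The function $F'-izF$ has Fourier coefficients $i(n-z)x_n$. By Parseval's identity and the support condition,

$$\sum_n\{1+(n-z)^2/\ell^2\}|x_n|^2\le M^2/\ell .$$

Also, $\sum_n\{1+(n-z)^2/\ell^2\}^{-1}\le1+\pi\ell$. The Cauchy–Schwarz inequality completes the proof. □
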